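\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true, urlcolor=blue, linkcolor=blue, citecolor=magenta]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}^{n-1}}
\newcommand{\Ko}{\mathcal{K}^n_o}
\newcommand{\Hm}{\mathcal{H}^{n-1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\artanh}{artanh}

\title[The logarithmic Minkowski problem with even data]{Symmetry and uniqueness for the logarithmic Minkowski problem with even data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in dimensions $n\le 6$ every convex body with even cone-volume measure is origin-symmetric, and that the same holds for the $L_p$ surface area measure when $0<p<1$. No regularity is assumed. It follows that for $0\le p<1$ the $L_p$ Minkowski problem has exactly one solution among all convex bodies whenever the density is close in $C^\alpha$ to an arbitrary positive even function. We also solve the anisotropic version of Firey's worn stone problem in these dimensions: under the Gauss curvature flow with even anisotropy, all smooth uniformly convex bodies have the same limit shape.
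\end{abstract}

\maketitle

\section{Introduction}

By Minkowski's theorem, a convex body $K\subset\R^n$ is determined up to translation by its surface area measure $S_K$. In particular, if $S_K$ is even, then $K$ has a center of symmetry. This paper is about the corresponding question for the cone-volume measure.

Let $\Ko$ be the set of convex bodies that contain the origin, possibly on the boundary. We write $h_K$ for the support function and $V(K)$ for the volume of $K$. For $p<1$, Lutwak's \emph{$L_p$ surface area measure} \cite{Lut93} of $K\in\Ko$ is
\begin{equation*}
S_p(K,\cdot)=h_K^{1-p}S_K ,
\end{equation*}
and $\frac1nS_0(K,\cdot)$ is the \emph{cone-volume measure}. The $L_p$ Minkowski problem asks for the bodies with $S_p(K,\cdot)$ equal to a given measure. The case $p=0$ is the logarithmic Minkowski problem. If the given measure has a density $f$, the problem is the Monge--Amp\`ere equation
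\begin{equation}\label{eq:MP}
h^{1-p}\det(\nabla^2h+hI)=f\quad\text{on }\bS .
\end{equation}
By a \emph{solution} of \eqref{eq:MP} we always mean a body $K\in\Ko$ with $S_p(K,\cdot)=f\,\Hm$.

For $0\le p<1$, uniqueness fails for general data \cite{Yag06,CLZ17,CLZ19}. The known positive results in dimensions $n\geq3$ are mainly of two kinds.

In the first kind the solution is arbitrary, but $f$ is constant or nearly so. For $f\equiv1$ and $p=0$, Firey \cite{Fir74} showed that the only origin-symmetric solution is the ball, and conjectured that the symmetry assumption is unnecessary. This was proved by Andrews \cite{And99} for $n=3$ and by Brendle, Choi, and Daskalopoulos \cite{BCD17} in general; see also \cite{IM23}. Uniqueness for $f$ close to $1$ was deduced from diameter estimates by Kim and Lee \cite{KL22} in the plane, by Chen, Feng, and Liu \cite{CFL22} for $n=3$ and $p=0$, and by B\"or\"oczky and Saroglou \cite{BS24} in all dimensions. See also \cite{HI25,BCLS25}.

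In the second kind $f$ is an arbitrary even function, but only origin-symmetric solutions are compared. This is the setting of the logarithmic Brunn--Minkowski conjecture \cite{BLYZ12,KM22,CHLL20}. The conjecture was recently proved in \cite{OAI26}, and Liu, Sun, and Xiong \cite{LSX26} extended the inequality to \emph{centered} bodies, that is, bodies with centroid at the origin.

These results leave open whether even data admit solutions that are not symmetric. The equation does not prescribe the centroid of a solution, so \cite{LSX26} does not answer this. In the plane, uniqueness for smooth even data goes back to Gage \cite{Gag93}. Our main result answers the question in dimensions up to six.

\begin{theorem}\label{thm:sym}
Let $2\le n\le6$, $p\in[0,1)$, and $K\in\Ko$. If $S_p(K,\cdot)$ is even, then $K=-K$. In particular, a convex body with even cone-volume measure is origin-symmetric.
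\end{theorem}

The existence theorems of \cite{BLYZ13,HLYZ10} therefore describe all solutions with even data, and not just the symmetric ones.

\begin{corollary}\label{cor:measure}
Let $2\le n\le 6$ and let $\mu$ be a nonzero finite even Borel measure on $\bS$.
\begin{enumerate}
\item $\mu$ is the cone-volume measure of some $K\in\Ko$ if and only if it satisfies the subspace concentration condition of \cite{BLYZ13}.
\item For $p\in(0,1)$, we have $\mu=S_p(K,\cdot)$ for some $K\in\Ko$ if and only if $\mu$ is not concentrated on a great subsphere. In that case $K$ is unique.
\end{enumerate}
\end{corollary}

The main step toward Theorem \ref{thm:sym} is the following inequality, which holds in every dimension.

\begin{theorem}\label{thm:ineq}
Let $n\ge2$ and let $K\subset\R^n$ be a centered convex body. Then
\begin{equation}\label{eq:ineq}
\int_{\bS}\log\left(\frac{h_{-K}-\varepsilon h_K}{(1-\varepsilon)h_K}\right)h_K\dd S_K\ge0
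\quad\text{for}\quad 0\le\varepsilon\le\varepsilon_n:=\frac{2}{(n+2)(n^2+2n-1)} .
\end{equation}
\end{theorem}

For $\varepsilon=0$ this is the centered logarithmic Minkowski inequality of \cite{LSX26} for the pair $K,-K$. When $p=0$, that inequality just fails to give Theorem \ref{thm:sym}: it leaves an error of sixth order in the asymmetry of $K$. A positive $\varepsilon$ gains a term of second order.

The gain comes from the fact that $K$ and $-K$ have the same covariance matrix. If both bodies are weighted by the same affine function, then their masses and centroids still agree, and \cite{LSX26} can be applied in $\R^{n+1}$. Averaging over the weights yields \eqref{eq:ineq}. Averaging over affine reweightings is a familiar device from localization methods; see \cite{Eld13}. The restriction $n\le6$ enters when the gain is compared with the error, in Lemma \ref{lem:key}. We do not know whether Theorem \ref{thm:sym} holds for $n\ge7$.

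\vspace{0.3cm}

The proof of Theorem \ref{thm:sym} is quantitative, and gives a diameter estimate and a positive lower bound for data that are almost even.

\begin{theorem}\label{thm:est}
Let $2\le n\le6$ and $p\in[0,1)$. There is $\gamma=\gamma(p)>0$ with the following property. If $f$ is a Borel function with $1/\Lambda\le f\le\Lambda$ and $f(u)\le e^{\gamma}f(-u)$ for all $u\in\bS$, then every solution $K$ of \eqref{eq:MP} satisfies $1/C\le h_K\le C$, where $C=C(p,\Lambda)$.
\end{theorem}

\begin{theorem}\label{thm:MP}
Let $2\le n\le6$, $p\in[0,1)$, $\alpha\in(0,1)$, and let $f_0\in C^\alpha(\bS)$ be positive and even. Then $f_0$ has a neighborhood in $C^\alpha(\bS)$ such that \eqref{eq:MP} has exactly one solution for each $f$ in it, even or not. Its support function is positive and belongs to $C^{2,\alpha}(\bS)$.
\end{theorem}

The case $n=2$, $f_0\equiv1$, $0<p<1$ is \cite[Theorem 1.2]{KL22}. The range $p\ge0$ is sharp, since for each $p\in(-n,0)$ there are smooth even data with more than one solution \cite{Mil24}. For general positive $f$, the support function of a solution may vanish \cite{BT17}.

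Finally we return to Firey's problem on the shape of worn stones. Let $f$ be smooth and positive, and let $\partial K_t$ move inward with speed $f(\nu)$ times the Gauss curvature, where $\nu$ is the outer normal. The support function of $K_t$ then satisfies
\begin{equation}\label{eq:flow}
\partial_th=-\frac{f}{\det(\nabla^2h+hI)} .
\end{equation}
If $K_0$ is smooth with positive curvature, the flow has a smooth solution on a finite interval $[0,T)$, and $K_t$ shrinks to a point $z_*$ as $t\to T$ \cite{And00}. The limit shape is known for constant $f$ \cite{And99,GN17,BCD17}, and for even $f$ in the plane \cite{Gag93,GL94}. For general $f$ one has convergence along subsequences to weak solutions of \eqref{eq:MP}; see \cite{BG23,CKL24}.

\begin{theorem}\label{thm:flow}
Let $2\le n\le6$, let $f\in C^\infty(\bS)$ be positive and even, and let $L$ be the solution of \eqref{eq:MP} with $p=0$. For every smooth convex body $K_0$ with positive curvature, the solution of \eqref{eq:flow} satisfies
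\begin{equation*}
\big(n(T-t)\big)^{-1/n}(K_t-z_*)\to L\quad\text{as }t\to T
\end{equation*}
in the Hausdorff distance.
\end{theorem}

Section \ref{sec:ineq} contains the proof of Theorem \ref{thm:ineq}, and Section \ref{sec:sym} that of Theorem \ref{thm:sym}. The diameter estimate is proved in Section \ref{sec:est}. Corollary \ref{cor:measure} and Theorem \ref{thm:MP} are proved in Section \ref{sec:unique}, and Theorem \ref{thm:flow} in Section \ref{sec:flow}. For standard facts on convex bodies we refer to \cite{Sch14}.

\section{Cone-volume measure of a convex body and its reflection}\label{sec:ineq}

We use the following theorem from the preprint \cite{LSX26}. Its origin-symmetric case is the main result of \cite{OAI26}.

\begin{theorem}[\cite{LSX26}]\label{thm:LSX}
Let $K,L\subset\R^m$ be centered convex bodies, let $t\in[0,1]$, and put
\begin{equation*}
W_t=\{x\in\R^m: x\cdot u\le h_K(u)^{1-t}h_L(u)^t\text{ for all }u\in\mathbb S^{m-1}\}.
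\end{equation*}
Then $V(W_t)\ge V(K)^{1-t}V(L)^t$.
\end{theorem}

Differentiating at $t=0$ by Aleksandrov's variational formula, we obtain
\begin{equation}\label{eq:logM}
\int_{\mathbb S^{m-1}}\log\left(\frac{h_L}{h_K}\right)h_K\dd S_K\ge V(K)\log\frac{V(L)}{V(K)}
\end{equation}
for all centered $K,L\subset\R^m$.

We call $K\subset\R^n$ \emph{isotropic} if a uniformly distributed point $X$ of $K$ has mean zero and covariance matrix $I$. The next lemma provides the affine weights.

\begin{lemma}\label{lem:pi}
Let $K\subset\R^n$ be isotropic and $0\le\varepsilon\le\varepsilon_n$. There is an even probability measure $\pi$, supported on finitely many $\theta\in\R^n$, such that $|\theta\cdot x|\le1$ on $K$ for each of these $\theta$, and
\begin{equation*}
\int\theta\otimes\theta\dd\pi(\theta)=\varepsilon I .
\end{equation*}
\end{lemma}

\begin{proof}
The function $h_K(u)-h_K(-u)$ is odd and continuous, so it has a zero on the unit sphere of every subspace of dimension at least two. Choosing the vectors one after another, we find an orthonormal basis $e_1,\dots,e_n$ with $h_K(e_i)=h_K(-e_i)$ for $i\le n-1$. Put $R_i=\max_{x\in K}|x\cdot e_i|$.

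Let $i\le n-1$. By Brunn's theorem, $X\cdot e_i$ has density $g^{n-1}$, where $g$ is nonnegative and concave on $[-R_i,R_i]$. Concavity implies that $g(t)/(R_i-t)$ is nondecreasing on $[0,R_i)$. Hence the law of $X\cdot e_i$, conditioned to be positive, stochastically dominates the law on $[0,R_i]$ with density proportional to $(R_i-t)^{n-1}$. The latter has second moment $2R_i^2/((n+1)(n+2))$. The same argument applies on the negative side. Since $X\cdot e_i$ has second moment $1$, we get $R_i^2\le\frac12(n+1)(n+2)$.

For the last direction we use that an isotropic body lies in the ball of radius $\sqrt{n(n+2)}$ about the origin \cite[Theorem 4.1]{KLS95}. Altogether,
\begin{equation*}
\sum_{i=1}^nR_i^2\le\tfrac12(n-1)(n+1)(n+2)+n(n+2)=\frac1{\varepsilon_n}.
\end{equation*}
Let $\pi$ give mass $\varepsilon R_i^2/2$ to each of the points $\pm e_i/R_i$, and the remaining mass to the origin.
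\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ineq}]
The inequality is invariant under $GL(n)$, so we may assume that $K$ is isotropic. Then $-K$ is isotropic as well. Take $\pi$ from Lemma \ref{lem:pi}. For $\theta$ in its support, define two convex bodies in $\R^{n+1}$ by
\begin{equation*}
K^{\pm}_\theta=\{(x,s): x\in\pm K,\ 0\le s\le1+\theta\cdot x\}.
\end{equation*}
Their volumes and centroids depend only on the moments of $\pm K$ of order at most two. Indeed, both have volume $V(K)$ and centroid
\begin{equation*}
z_\theta=\left(\theta,\tfrac12(1+|\theta|^2)\right).
\end{equation*}

We apply \eqref{eq:logM} in $\R^{n+1}$ to the pair $K^+_\theta-z_\theta$, $K^-_\theta-z_\theta$. The right-hand side is zero. The boundary of $K_\theta^+$ consists of a bottom facet, a top facet, and a lateral part. The hyperplanes $\{s=0\}$ and $\{s=1+\theta\cdot x\}$ support both bodies, so the two facets contribute nothing to the left-hand side.

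The lateral part has height $1+\theta\cdot x$ over $x\in\partial K$. Its normal there is $(\nu,0)$, where $\nu=\nu(x)$ is the outer unit normal of $K$. Write
\begin{equation*}
k=h_K(\nu)=x\cdot\nu,\qquad \tilde k=h_{-K}(\nu).
\end{equation*}
In the direction $(\nu,0)$, the two centered bodies have the positive support numbers $k-\theta\cdot\nu$ and $\tilde k-\theta\cdot\nu$. Therefore
\begin{equation}\label{eq:lift}
\int_{\partial K}(1+\theta\cdot x)\,G_x(\theta\cdot\nu)\dd\Hm(x)\ge0,
\quad\text{where}\quad G_x(y)=(k-y)\log\frac{\tilde k-y}{k-y}.
\end{equation}

The function $G_x$ is concave on $\{y<\min\{k,\tilde k\}\}$, because $(s,t)\mapsto s\log(t/s)$ is concave. For fixed $x$, the measure $(1+\theta\cdot x)\dd\pi(\theta)$ is a probability measure, and
\begin{equation*}
\int(\theta\cdot\nu)(1+\theta\cdot x)\dd\pi(\theta)=\varepsilon\,x\cdot\nu=\varepsilon k .
\end{equation*}
Integrating \eqref{eq:lift} against $\pi$ and using Jensen's inequality, we conclude that $\int_{\partial K}G_x(\varepsilon k)\dd\Hm\ge0$. After division by $1-\varepsilon$, this is \eqref{eq:ineq}.
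\end{proof}

\section{Symmetry of solution}\label{sec:sym}

From now on $2\le n\le6$, and integrals are taken over $\bS$ unless indicated otherwise. Let $K\in\Ko$ have centroid $c$. We introduce the even function $a$ and the even measures $\bar S$ and $\sigma$ by
\begin{equation*}
a=\tfrac12(h_K+h_{-K}),\qquad \bar S=\tfrac12(S_K+S_{-K}),\qquad \sigma=a\bar S .
\end{equation*}
The asymmetry of $K$ is recorded by three odd functions $\beta,\kappa,\delta$ with values in $[-1,1]$, defined by
\begin{equation*}
h_K=(1+\beta)a,\qquad h_{K-c}=(1+\kappa)a,\qquad S_K=(1-\delta)\bar S .
\end{equation*}
Since $-(K-c)\subset n(K-c)$, we have
\begin{equation}\label{eq:kappa}
|\kappa|\le\frac{n-1}{n+1}\le\frac57 .
\end{equation}
Moreover $(\beta-\kappa)a=c\cdot u$. As $S_K$ and $\bar S$ have barycenter zero, it follows that
\begin{equation}\label{eq:closure}
\int\delta(\beta-\kappa)\dd\sigma=0 .
\end{equation}

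\begin{lemma}\label{lem:key}
Every $K\in\Ko$ satisfies
\begin{equation*}
\int(\kappa^2+\delta^2)\dd\sigma\le14000\int\delta(\delta-\beta)\dd\sigma .
\end{equation*}
\end{lemma}

\begin{proof}
We apply Theorem \ref{thm:ineq} to $K-c$ with $\varepsilon=\varepsilon_6=1/188\le\varepsilon_n$. Put $r=(1-\kappa)/(1+\kappa)$ and $\eta=1/187$. Then
\begin{equation*}
\log\frac{r-\varepsilon}{1-\varepsilon}=\log r+\log\left(1+\eta\Big(1-\frac1r\Big)\right)\le\log r+\eta\Big(1-\frac1r\Big).
\end{equation*}
Hence \eqref{eq:ineq} implies
\begin{equation}\label{eq:step}
\int\left(-2\artanh\kappa-2\eta\,\frac{\kappa+\kappa^2}{1-\kappa^2}\right)\big((1-\kappa\delta)+(\kappa-\delta)\big)\dd\sigma\ge0 .
\end{equation}
Since $\sigma$ is even, only the even part of the integrand matters. With $d=\delta-\kappa$, this part equals
\begin{equation*}
2d\artanh\kappa-2\eta\,\frac{-\kappa d+\kappa^2(1-\kappa^2-\kappa d)}{1-\kappa^2}=2B\kappa d-2\eta\kappa^2,
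\end{equation*}
where
\begin{equation*}
B=\frac{\artanh\kappa}{\kappa}+\eta\,\frac{1+\kappa^2}{1-\kappa^2}
\end{equation*}
and the first quotient is read as $1$ at $\kappa=0$. Thus \eqref{eq:step} says that
\begin{equation}\label{eq:B}
\int(B\kappa d-\eta\kappa^2)\dd\sigma\ge0 .
\end{equation}

The function $B$ increases with $|\kappa|$, so \eqref{eq:kappa} gives
\begin{equation*}
1\le B\le\frac7{10}\log6+\frac{37}{12\cdot187}<1.271<\frac97 .
\end{equation*}
In particular $|B-\frac87|\le\frac17$. By \eqref{eq:closure} we have $\int\delta(\delta-\beta)\dd\sigma=\int(\kappa+d)d\dd\sigma$. Combining this with \eqref{eq:B} and with $\frac17|\kappa d|\le d^2+\kappa^2/196$, we obtain
\begin{align*}
\frac87\int\delta(\delta-\beta)\dd\sigma
&\ge\int\left(\frac87d^2+\Big(\frac87-B\Big)\kappa d+\frac{\kappa^2}{187}\right)\dd\sigma\\
&\ge\int\left(\frac{d^2}7+\Big(\frac1{187}-\frac1{196}\Big)\kappa^2\right)\dd\sigma
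\ge\int\left(\frac{d^2}7+\frac{\kappa^2}{4075}\right)\dd\sigma .
\end{align*}
The lemma follows, because $\kappa^2+\delta^2\le3\kappa^2+2d^2$ and $\frac87\cdot3\cdot4075<14000$.
\end{proof}

Lemma \ref{lem:key} holds for every body. Evenness of $S_p(K,\cdot)$ is used only to determine the sign of its right-hand side. For $p\in[0,1)$, set
\begin{equation*}
\delta_0=\tanh\big((1-p)\artanh\beta\big),
\end{equation*}
with $\delta_0=\pm1$ where $\beta=\pm1$. Then $\delta_0$ has the sign of $\beta$, and concavity of $\tanh$ on $[0,\infty)$ gives
\begin{equation}\label{eq:delta0}
(1-p)|\beta|\le|\delta_0|\le|\beta|,\qquad \delta_0(\delta_0-\beta)\le0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
The hypothesis says that $S_p(K,\cdot)=S_p(-K,\cdot)$, that is,
\begin{equation*}
(1+\beta)^{1-p}(1-\delta)=(1-\beta)^{1-p}(1+\delta)\quad\sigma\text{-a.e.}
\end{equation*}
This is equivalent to $\delta=\delta_0$, also at points where $\beta=\pm1$. By \eqref{eq:delta0} and Lemma \ref{lem:key}, we get $\kappa=\delta=0$, and then $\beta=0$, almost everywhere with respect to $\sigma$.

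From $\delta=0$ we have $S_K=S_{-K}$, so $K$ is symmetric about $c$ by Minkowski's uniqueness theorem. From $\beta=\kappa$ we have $c\cdot u=0$ for $S_K$-almost every $u$. Since $S_K$ is not concentrated on a great subsphere, $c=0$.
\end{proof}

\section{Diameter estimate}\label{sec:est}

We first show that the origin is close to the centroid, and then bound the eccentricity.

\begin{proof}[Proof of Theorem \ref{thm:est}]
Let $\gamma\le1$, to be fixed below. The measures $f(-u)S_p(K,\cdot)$ and $f(u)S_p(-K,\cdot)$ coincide. Hence, $\sigma$-almost everywhere, either $\delta=\beta=\pm1$, or $|\beta|<1$ and
\begin{equation*}
\artanh\delta=(1-p)\artanh\beta+\frac12\log\frac{f(-u)}{f(u)} .
\end{equation*}
In both cases $|\delta-\delta_0|\le\gamma$. By \eqref{eq:delta0} it follows that
\begin{equation*}
\delta(\delta-\beta)\le3\gamma,\qquad|\beta|\le\frac{|\delta|+\gamma}{1-p}.
\end{equation*}
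Also, \eqref{eq:kappa} gives $\sigma(\bS)=\int a\dd S_K\le\frac72\int h_{K-c}\dd S_K\le21V(K)$. Lemma \ref{lem:key} and the Cauchy--Schwarz inequality now yield
\begin{equation}\label{eq:L1}
\int|c\cdot u|\dd S_K=\int|\beta-\kappa|\dd\sigma\le\frac{C_0\sqrt\gamma}{1-p}\,V(K)
\end{equation}
with an absolute constant $C_0$.

Given $\xi\in\bS$, let $m$ be the midpoint of the interval $\{x\cdot\xi:x\in K\}$, so that $|x\cdot\xi-m|\le a(\xi)$ on $K$. By the divergence theorem,
\begin{equation*}
V(K)\,|c\cdot\xi|=\left|\int_{\partial K}(x\cdot\xi-m)(c\cdot\nu)\dd\Hm\right|\le a(\xi)\int|c\cdot u|\dd S_K .
\end{equation*}
We fix $\gamma$ so that $C_0\sqrt\gamma\le(1-p)/7$. Then \eqref{eq:L1} gives $|\beta-\kappa|\le1/7$ on all of $\bS$. Together with \eqref{eq:kappa}, this shows that $a/7\le h_K\le2a$.

Below, $C$ and the constants implicit in $\asymp$ depend only on $p$ and $\Lambda$. We apply John's theorem to the symmetric body with support function $a$. After a rotation, $h_K(u)\asymp|Au|$ with $A=\operatorname{diag}(r_1,\dots,r_n)$ and $r_1\le\dots\le r_n$. Since $h_K>0$, we have $S_K=h_K^{p-1}f\,\Hm$. Therefore
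\begin{equation}\label{eq:vol}
r_1\cdots r_n\asymp nV(K)=\int h_K^pf\dd\Hm\asymp r_n^p .
\end{equation}
Let $s=(1+p)/2$. We use the divergence theorem again, together with $r_1|u_1|\le r_1^s|Au|^{1-s}$ and $|Au|\ge r_n|u_n|$:
\begin{align*}
V(K)=\int_{\partial K}x_1\nu_1\dd\Hm
&\le C\int r_1|u_1|\,|Au|^{p-1}\dd\Hm\\
&\le Cr_1^sr_n^{p-s}\int|u_n|^{p-s}\dd\Hm .
\end{align*}
The last integral is finite because $0<s-p\le1/2$. Comparing with \eqref{eq:vol}, we find $r_1\asymp r_n$. Then \eqref{eq:vol} becomes $r_n^n\asymp r_n^p$. So $r_n\asymp1$, and $h_K\asymp1$.
\end{proof}

\section{Uniqueness and positivity of solution}\label{sec:unique}

Let $\mathcal U$ be the set of positive $h\in C^2(\bS)$ with $\nabla^2h+hI>0$. For $h=e^w\in\mathcal U$, let $V(w)$ be the volume of the corresponding body, and put
\begin{equation*}
m(w)=h\det(\nabla^2h+hI),\qquad F(w)=\log V(w).
\end{equation*}
Then $F$ is smooth on an open subset of $C^2(\bS)$, and
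\begin{equation}\label{eq:DF}
nV(w)=\int m(w)\dd\Hm,\qquad DF(w)\psi=\frac1{V(w)}\int\psi\,m(w)\dd\Hm .
\end{equation}
For $\psi\in C^2(\bS)$, write $R=\nabla^2h+hI$ and define the symmetric matrices
\begin{align*}
P&=R^{-1/2}(h\nabla^2\psi+\nabla h\otimes\nabla\psi+\nabla\psi\otimes\nabla h)R^{-1/2},\\
Q&=h\,R^{-1/2}(\nabla\psi\otimes\nabla\psi)R^{-1/2}.
\end{align*}
Direct computation gives $m(w+t\psi)=m(w)\,e^{nt\psi}\det(I+tP+t^2Q)$. Hence
\begin{equation}\label{eq:expand}
\log m(w+t\psi)=\log m(w)+t(n\psi+\tr P)+t^2\left(\tr Q-\tfrac12\tr P^2\right)+O(t^3).
\end{equation}

The next two lemmas concern symmetric bodies. They are consequences of the logarithmic Brunn--Minkowski inequality, and we include their proofs for completeness. The idea of varying the body in a case of equality is also used in \cite{vH23}.

\begin{lemma}\label{lem:strict}
Let $e^w\in\mathcal U$ be even and let $\psi\in C^2(\bS)$ be even. Then $D^2F(w)(\psi,\psi)\le0$, with equality only if $\psi$ is constant.
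\end{lemma}

\begin{proof}
By Theorem \ref{thm:LSX}, $F$ is concave on a neighborhood of $w$ in the space of even $C^2$ functions. This proves the inequality.

Suppose that equality holds, and let $\chi$ be even. Since $D^2F(w)$ is semidefinite, $D^2F(w)(\psi,\chi)=0$. Since $w$ is a local maximum of $w'\mapsto D^2F(w')(\psi,\psi)$, also $D^3F(w)(\psi,\psi,\chi)=0$. By \eqref{eq:DF}, the first two $t$-derivatives of the even function $m(w+t\psi)/V(w+t\psi)$ therefore vanish at $t=0$. By \eqref{eq:expand} and $D^2F(w)(\psi,\psi)=0$, this means
\begin{equation*}
n\psi+\tr P=DF(w)\psi,\qquad\tr P^2=2\tr Q .
\end{equation*}
At a critical point of $\psi$ we have $Q=0$, hence $P=0$, hence $n\psi=DF(w)\psi$. So the maximum and the minimum of $\psi$ agree.
\end{proof}

\begin{lemma}\label{lem:even}
Let $K,L$ be origin-symmetric with $S_p(K,\cdot)=S_p(L,\cdot)$. Assume that $p\in(0,1)$, or that $p=0$ and $h_K,h_L\in\mathcal U$. Then $K=L$.
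\end{lemma}

\begin{proof}
Put $\psi=\log(h_L/h_K)$. For $p\in(0,1)$, Jensen's inequality and \eqref{eq:logM} give
\begin{equation*}
\frac{V(L)}{V(K)}=\frac1{nV(K)}\int e^{p\psi}h_K\dd S_K\ge\left(\frac{V(L)}{V(K)}\right)^{p/n}.
\end{equation*}
Thus $V(L)\ge V(K)$, and the volumes are equal by symmetry. Equality in Jensen's inequality shows that $\psi=0$ almost everywhere for $S_p(K,\cdot)$. Hence $S_K=S_L$, and $K=L$.

For $p=0$ the volumes are equal. Applying \eqref{eq:logM} to $(K,L)$ and to $(L,K)$, we get $DF(w)\psi=0$ for $w=\log h_K$. By Theorem \ref{thm:LSX}, $F(w+t\psi)\ge F(w)$ for small $t>0$, so $D^2F(w)(\psi,\psi)\ge0$. By Lemma \ref{lem:strict}, $\psi$ is constant, and therefore zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:measure}]
By Theorem \ref{thm:sym}, every solution is origin-symmetric. In the class of origin-symmetric bodies, the subspace concentration condition is necessary and sufficient for $p=0$ by \cite{BLYZ13}. For $p\in(0,1)$ the stated condition is sufficient by \cite{HLYZ10}. It is necessary because $S_p(K,\cdot)$ and $S_K$ have the same support when $h_K>0$. Uniqueness is Lemma \ref{lem:even}.
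\end{proof}

We now show that the linearization of \eqref{eq:MP} at a symmetric body has no kernel. For odd perturbations this rests on Lemma \ref{lem:key}.

\begin{lemma}\label{lem:kernel}
Let $p\in[0,1)$ and let $h=e^w\in\mathcal U$ be even. If $\psi\in C^2(\bS)$ satisfies $(n-p)\psi+\tr P=0$, then $\psi=0$.
\end{lemma}

\begin{proof}
The even and odd parts of $\psi$ satisfy the same equation, so we treat them separately.

Let $\psi$ be even. By \eqref{eq:DF} and \eqref{eq:expand}, the derivative of $nV(w+t\psi)$ at $t=0$ equals both $n\int\psi\,m(w)\dd\Hm$ and $p\int\psi\,m(w)\dd\Hm$. Hence $DF(w)\psi=0$, and
\begin{equation*}
D^2F(w)(\psi,\psi)=\frac{p}{V(w)}\int\psi^2m(w)\dd\Hm\ge0 .
\end{equation*}
By Lemma \ref{lem:strict}, $\psi$ is constant, and therefore zero.

Let $\psi$ be odd. For small $t$, consider the body with support function $h(1+t\psi)$. By \eqref{eq:expand}, its surface area measure has density $(1-(1-p)t\psi+O(t^2))\det R$. In the notation of Section \ref{sec:sym}, this body has
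\begin{equation*}
\beta=t\psi,\qquad\delta=(1-p)t\psi+O(t^2),\qquad\sigma=(1+O(t))\,m(w)\,\Hm .
\end{equation*}
We divide the inequality of Lemma \ref{lem:key} by $t^2$ and let $t\to0$. This gives
\begin{equation*}
(1-p)^2\int\psi^2m(w)\dd\Hm\le-14000\,p(1-p)\int\psi^2m(w)\dd\Hm\le0,
\end{equation*}
so $\psi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:MP}]
Let $f$ be close to $f_0$ in $C^\alpha$. By Theorem \ref{thm:est}, the support functions of all solutions are uniformly bounded from above and away from zero. Thus $fh^{p-1}$ is uniformly positive and bounded in $C^\alpha$. By Caffarelli's regularity theory \cite{Caf90a,Caf90b}, these support functions belong to $\mathcal U$ and are uniformly bounded in $C^{2,\alpha}$.

For $f=f_0$ there is an origin-symmetric solution \cite{BLYZ13,HLYZ10}, with support function $h_0$. By Theorem \ref{thm:sym} and Lemma \ref{lem:even}, it is the only solution.

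Regard the left-hand side of \eqref{eq:MP} as a smooth map from a neighborhood of $h_0$ in $C^{2,\alpha/2}$ to $C^{\alpha/2}$. By \eqref{eq:expand}, its derivative at $h_0$ sends $h_0\psi$ to $f_0\,((n-p)\psi+\tr P)$. This elliptic operator has index zero, and it is injective by Lemma \ref{lem:kernel}. By the inverse function theorem, there is a $C^{2,\alpha/2}$ neighborhood $\mathcal N$ of $h_0$ that contains exactly one solution for each $f$ near $f_0$.

Finally, suppose that $f_j\to f_0$ in $C^\alpha$ and that $h_j\notin\mathcal N$ are corresponding solutions. By the uniform estimates, a subsequence converges in $C^{2,\alpha/2}$ to a solution for $f_0$. This limit must be $h_0$, a contradiction.
\end{proof}

\section{Convergence of the flow}\label{sec:flow}

We use the entropy of Firey \cite{Fir74}, maximized over the choice of origin as in \cite{GN17,BG23}. The uniqueness in Theorem \ref{thm:MP} identifies the limit.

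\begin{proof}[Proof of Theorem \ref{thm:flow}]
Along the flow, $\frac{\mathrm d}{\mathrm dt}V(K_t)=-\int f\dd\Hm=-nV(L)$. Hence $V(K_t)=\lambda^nV(L)$, where $\lambda=(n(T-t))^{1/n}$. We take $s=-\log\lambda$ as the time variable and write $K(s)$ for $K_t$. Let $\mu$ be the probability measure proportional to $f\,\Hm$. For $z$ in the interior of $K(s)$, put
\begin{equation*}
E(s,z)=\int\log\frac{h_{K(s)-z}}{\lambda}\dd\mu,\qquad\mathcal E(s)=\sup_zE(s,z).
\end{equation*}
Let $\rho=\rho(s,z)$ be the density of $S_0(\lambda^{-1}(K(s)-z),\cdot)$ with respect to $f\,\Hm$. Then $\int\rho\dd\mu=1$, and \eqref{eq:flow} gives
\begin{equation}\label{eq:entropy}
\partial_sE=1-\int\frac{\dd\mu}{\rho}=-\int\frac{(\rho-1)^2}{\rho}\dd\mu\le-\|\rho-1\|_{L^1(\mu)}^2 .
\end{equation}
The bodies $K(s)$ are nested, so $\mathcal E$ is nonincreasing.

Let $D(s)$ be the diameter of $\lambda^{-1}K(s)$, attained in a direction $e$. If $z$ is the centroid of $K(s)$, then $\lambda^{-1}h_{K(s)-z}(u)\ge D(s)|u\cdot e|/(n+1)$. Hence $\mathcal E(s)\ge\log D(s)-C$. Since $\lambda^{-1}K(s)$ has fixed volume, $D(s)$ is bounded away from zero. It follows that $D(s)$ is bounded and that $\mathcal E(s)$ decreases to a finite limit $\mathcal E_\infty$.

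Let $s_j\to\infty$, and choose $\tau_j>0$ with $\tau_j\to0$ and $\mathcal E(s_j)-\mathcal E_\infty\le\tau_j^2$. Choose $z_j$ in the interior of $K(s_j+\tau_j)$ with $E(s_j+\tau_j,z_j)\ge\mathcal E_\infty-\tau_j^2$. By \eqref{eq:entropy}, there is $s_j'\in[s_j,s_j+\tau_j]$ such that
\begin{equation*}
\|\rho(s_j',z_j)-1\|_{L^1(\mu)}^2\le2\tau_j .
\end{equation*}
The bodies $M_j=e^{s_j'}(K(s_j')-z_j)$ contain the origin, have volume $V(L)$, and have bounded diameter. By the weak continuity of surface area measures, each of their limit points solves \eqref{eq:MP} with $p=0$. Thus $M_j\to L$ by Theorem \ref{thm:MP}. The bodies $e^{s_j}(K(s_j)-z_j)$ contain $e^{-\tau_j}M_j$ and have volume $V(L)$, so they converge to $L$ as well. As the sequence $s_j$ was arbitrary and $L$ is centered, we have shown that
\begin{equation*}
\lambda^{-1}(K_t-c_t)\to L\quad\text{as }t\to T,
\end{equation*}
where $c_t$ is the centroid of $K_t$.

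It remains to replace $c_t$ by $z_*$. We have $K_t\subset c_t+(1+\epsilon_t)\lambda L$ with $\epsilon_t>0$ and $\epsilon_t\to0$. The bodies
\begin{equation*}
c_t+\big((1+\epsilon_t)^n\lambda^n-n(t'-t)\big)^{1/n}L,\qquad t\le t'<T,
\end{equation*}
solve \eqref{eq:flow} in the variable $t'$. By the comparison principle they contain $K_{t'}$, and hence $z_*$. Letting $t'\to T$, we obtain $\lambda^{-1}(z_*-c_t)\in((1+\epsilon_t)^n-1)^{1/n}L$. This tends to zero as $t\to T$, which completes the proof.
\end{proof}

\end{document}
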